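\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\D}{\mathsf D}
\newcommand{\bw}{\mathbf w}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Res}{Res}
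\DeclareMathOperator{\Hom}{Hom}

\title{On the graded characters of Springer fibers for classical types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a formula of Lascoux--Sch\"utzenberger type for the graded Springer representations of symplectic, orthogonal and spin groups. Their multiplicities are generating functions of pairs of semistandard tableaux with respect to a charge statistic. The formula covers every unipotent class, every local system and every characteristic. It gives the Betti numbers of Springer fibers without recursion, and it extends Kim's restriction formula from one maximal parabolic subgroup to the whole Weyl group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $u$ be a unipotent element of a connected reductive group $G$. The Weyl group $W$ acts on the cohomology of the Springer fiber $\cB_u$ \cite{Spr}. The graded multiplicities of this action are local intersection cohomology polynomials of unipotent classes \cite{L81,BM}. In type $A$ they are the Kostka--Foulkes polynomials, which count semistandard tableaux by charge \cite{LaS}. In general they are computed by the algorithm of Shoji \cite{S83} and Lusztig \cite{L86}, which solves a matrix equation indexed by all characters of $W$.

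Several more explicit results are known for classical groups. In odd characteristic, Kim \cite[Theorem 4.1]{Kim} expressed the restriction of $H^*(\cB_u)$ to the parabolic subgroup of corank one and of the same type in terms of smaller Springer fibers. This gives a recursion for the Betti numbers, but it does not determine the representation. He also determined the ungraded representation \cite{Kim2}. Shoji \cite{S01,S02,S18} reformulated the algorithm using Hall--Littlewood functions attached to symbols. His raising operator formula was extended by Waldspurger \cite{Wa} and La \cite{La} to the multiplicities for symplectic Jordan types with only even parts and orthogonal Jordan types with only odd parts. These formulas are alternating sums.

Here we determine the whole graded representation, with no hypothesis on the class or the characteristic, by a sum of powers of $t$ over pairs of tableaux (Theorem \ref{thm:main}). The result holds in every series of the generalized Springer correspondence. One case retains a sign. For a degenerate (very even) class and a degenerate character in type $D$, we obtain positive formulas for the sum and the difference of the two multiplicities, rather than for each of them.

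The proof has two parts. We first write each graded character as a product of creation operators applied to $1$. The operators are those of Orr and Shimozono \cite{OS1} for the cyclic quiver with two vertices, which generalize those of Jing \cite{Ji} and Garsia \cite{Ga}. The parity hypothesis of \cite{Wa,La} is removed by a two-term operator attached to each pair of parts of the other parity. We then expand these products in Schur functions. Up to conventions, the resulting rule (Proposition \ref{prop:cat}) is the two-vertex, one-row case of the catabolism conjecture of \cite{OS1}, for which special cases were proved in \cite{LiS,OS2}. Our proof of it adapts the Demazure crystal method of Blasiak, Morse and Pun \cite{BMP}, which builds on Naoi \cite{Na}.

Sections \ref{sec:setup} and \ref{sec:sym} fix notation and introduce the combinatorial objects, and Section \ref{sec:main} contains the main theorem and examples. The operators are defined in Section \ref{sec:op}. Their orthogonality is proved in Section \ref{sec:orth}, and their Schur expansion in Section \ref{sec:cat}. Section \ref{sec:proof} assembles the proof. In Section \ref{sec:res} we deduce restriction formulas for all maximal parabolic subgroups and recover Kim's theorem.

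\section{Setup}\label{sec:setup}
Let $R$ be the ring of symmetric functions in two alphabets $X,Y$ over $\mathbb Q(t)$. We use plethystic notation, with $\Omega[Z]=\sum_k h_k[Z]$, and we refer to $X$ and $Y$ as \emph{colors}. For a bipartition $\mu=(\alpha,\beta)$ put $s_\mu=s_\alpha[X]s_\beta[Y]$.

Let $W_n$ be the Weyl group of type $B_n$, and $W_n'\subset W_n$ that of type $D_n$. We identify class functions on $W_n$ with the degree $n$ part of $R$ \cite[I, Appendix B]{Mac}. Then the $s_\mu$ are the irreducible characters, $s_{((n),\emptyset)}$ is trivial, and $s_{(\emptyset,(1^n))}$ is the sign. The exchange $\tau$ of $X$ and $Y$ is multiplication by the linear character with kernel $W_n'$.

For class functions on $W=W_n$ or $W_n'$, set
\[
\langle f,g\rangle_t=\frac1{|W|}\sum_{w\in W}f(w)g(w)\det(1-tw).
\]
A positive $k$-cycle contributes $1-t^k$ to the determinant, and a negative one contributes $1+t^k$. Hence on $W_n$ we have
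\[
\langle f,g\rangle_t=\langle f,\theta g\rangle_0,\qquad\text{where }\theta g=g[X-tY,\,Y-tX].
\]

Let $G$ be $Sp_N$, $SO_N$ or $Spin_N$ over the algebraic closure of a finite field. Consider pairs $(C,\cE)$, where $C$ is a unipotent class and $\cE$ is an irreducible equivariant local system on $C$. The generalized Springer correspondence \cite{L84} divides these pairs into series. It labels the pairs in a series by the irreducible characters of a group $W=W_n$ or $W_n'$. If $\chi,\chi'$ label $(C,\cE),(C',\cE')$, put
\[
K_{\chi',\chi}(t)=\sum_i\big[\mathcal H^{2i}IC(\overline{C'},\cE')|_C:\cE\big]\,t^{(\dim C'-\dim C)/2-i},
\qquad \bK_\chi=\sum_{\chi'}K_{\chi',\chi}(t)\chi'.
\]
Odd cohomology sheaves vanish, and so do multiplicities between different series \cite[24.8]{L86}.

In the principal series $W$ is the Weyl group of $G$. If $u\in C$ and $\cE$ corresponds to the character $\epsilon$ of the component group $A(u)$, then by \cite{BM}
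\[
\bK_\chi=\sum_i t^{\dim\cB_u-i}\,\Hom_{A(u)}(\epsilon,H^{2i}(\cB_u)).
\]
In odd characteristic, the function $\mathbf{TSp}_x(\lambda,z)$ of \cite{Kim} is therefore $x^{\dim\cB_u}\sum_\epsilon\epsilon(z)\bK_{\lambda,\epsilon}|_{t=1/x}$.

We use the following theorem, which holds for classical groups in every characteristic.

\begin{thm}[{\cite[24.4, 24.8]{L86}}]\label{thm:LS}
In the notation above:
\begin{enumerate}
\item $\bK_\chi-\chi$ is a combination of characters $\chi'$ with $C\subset\overline{C'}\setminus C'$;
\item $\langle\bK_\chi,\bK_{\chi'}\rangle_t=0$ if $C\ne C'$.
\end{enumerate}
\end{thm}

Part (2) is the matrix equation of \cite[24.4]{L86} with both sides inverted. Up to normalization, the right side of that equation is the matrix of multiplication by $\det(1-tw)^{-1}$.

\section{Symbols and standard words}\label{sec:sym}
\subsection{Symbols}
Fix an integer $r\ge2$ and a real number $s$. The \emph{symbol} of a bipartition $\mu=(\alpha,\beta)$ of $n$ consists of the \emph{entries}
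\[
A_i=\alpha_i-ri\quad(\text{color }X),\qquad B_i=\beta_i-ri-s\quad(\text{color }Y),\qquad i\ge1.
\]
The \emph{size} of $A_i$ is $\alpha_i$, and that of $B_i$ is $\beta_i$. List the entries as $\xi_1\ge\xi_2\ge\cdots$, with colors $c_j$ and sizes $\gamma_j$. Put
\[
\sigma_k(\mu)=\xi_1+\dots+\xi_k,\qquad \fa(\mu)=\sum_{k\ge1}\big(n+\sigma_k(\emptyset)-\sigma_k(\mu)\big).
\]
The last sum is finite. For bipartitions of $n$, write $\mu\le\nu$ if $\sigma_k(\mu)\le\sigma_k(\nu)$ for all $k$. Write $\mu\sim\nu$ if equality always holds, and $\mu<\nu$ otherwise. Thus $\mu<\nu$ implies $\fa(\mu)>\fa(\nu)$.

Two entries are \emph{linked} if they have different colors and differ by less than $1$. Entries of one color differ by integers $\ge r$, so linked pairs are adjacent in the list and pairwise disjoint. The list is thus cut into \emph{blocks}, each of which is a single entry or a linked pair.

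\subsection{The generalized Springer correspondence}\label{ss:gsc}
The series are indexed by a defect $d$, and in the last row below also by a central character. We attach parameters to them as follows.
\[
\begin{array}{l|c|c|c|l}
G&\text{characteristic}&r&s&\text{defect}\\\hline
Sp_N&\ne2&2&2d-1&d\text{ odd}\\
SO_N&\ne2&2&2d&d\ge0,\ d\equiv N\bmod 2\\
Sp_N&2&4&4d-2&d\text{ odd}\\
SO_N,\ N\text{ even}&2&4&4d&d\ge0\text{ even}\\
Spin_N&\ne2&2&2d-\frac12&d\equiv N\bmod4
\end{array}
\]
The last row concerns the series not coming from $SO_N$. The remaining groups in characteristic $2$ reduce to these by bijective isogenies. The principal series is the one with $d\in\{0,1\}$ in the first four rows.

We have $W=W_n$ for some $n$, except in the principal series of $SO_{2n}$. The pairs in a series with $W=W_n$ are labeled by bipartitions $\mu$ of $n$. Outside the principal series, conventions differ as to whether $\mu$ corresponds to $s_\mu$ or $\tau s_\mu$. This does not affect Theorem \ref{thm:LS}, and we use $s_\mu$. In the principal series of $SO_{2n}$ we have $W=W_n'$. There $(\alpha,\beta)$ and $(\beta,\alpha)$ label the same pair, and $(\alpha,\alpha)$ labels two pairs.

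For the first four rows, the label is defined by the symbols of \cite[\S\S11--13]{L84} and \cite{LS}. Ours are obtained from them by shifting infinitely often and subtracting a constant depending on the series. We need two of their properties.
\begin{itemize}
\item Before that subtraction, the symbols attached to one class have the same multiset of entries.
\item The trivial local system lies in the principal series, and its symbol satisfies $A_1\ge B_1\ge A_2\ge\cdots$.
\end{itemize}

In odd characteristic the symbol is read off from the Jordan type $\lambda$, padded with zeros. Let $\kappa=0$ for $Sp_N$ and $\kappa=1$ for $SO_N$, and call a part $i$ \emph{good} if $i+\kappa$ is even. A local system is a sign function $\epsilon$ on the good parts, with $\epsilon(0)=1$ for $Sp_N$, and taken up to a global sign for $SO_N$. Up to a common constant, the entries are as follows.
\begin{itemize}
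\item A good part $\lambda_j$ gives $\xi_j=(\lambda_j+\kappa)/2-j$. Its color is $X$ if $\epsilon(\lambda_j)=(-1)^{j+1}$, and $Y$ otherwise.
\item The other parts are grouped in pairs $\lambda_j=\lambda_{j+1}$. Each gives a linked pair $\xi_j=\xi_{j+1}=(\lambda_j+\kappa-1)/2-j$.
\end{itemize}

In the last row, a pair in a given series is determined by its Jordan type $\lambda$, which has distinct odd parts. Lusztig's rule \cite[\S14]{L04} can be put as follows. Group the even parts, including some zeros, in pairs, and replace each pair $(e,e)$ by $(e-1,e+1)$. Call the resulting sequence $\tilde\lambda$, and put $d_j=\sum_{l>j}(-1)^{(\tilde\lambda_l-1)/2}$. Then $d=d_0$. The partition $\alpha$ lists the numbers $(\tilde\lambda_j-1)/4-d_j$ for $\tilde\lambda_j\equiv1\bmod4$, and $\beta$ lists the numbers $(\tilde\lambda_j-3)/4+d_j$ for $\tilde\lambda_j\equiv3\bmod4$.

\begin{lem}\label{lem:a}
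Let $\mu,\nu$ label pairs in one series, on classes $C,C'$. If $C=C'$ then $\fa(\mu)=\fa(\nu)$. If $C\subset\overline{C'}\setminus C'$ then $\fa(\mu)>\fa(\nu)$. In the principal series, $\fa(\mu)=\dim\cB_u$ for $u\in C$.
\end{lem}

\begin{proof}
Consider the first four rows. The difference $\fa(\mu)-\fa(\nu)=\sum_k(\sigma_k(\nu)-\sigma_k(\mu))$ depends only on the two multisets of entries. So we may assume that both local systems are trivial. Interlacing then gives
\[
\fa(\mu)=\sum_i(2i-2)\alpha_i+\sum_i(2i-1)\beta_i,
\]
and in type $D$ it also gives $|\beta|\le|\alpha|$. This number is the lowest degree in which the Springer character occurs in the coinvariant algebra \cite[\S\S5.5--5.6]{GP}. That degree is $\dim\cB_u$ by \cite{BM}, and all claims follow.

In the last row, substituting Lusztig's rule gives $\xi_j=(\tilde\lambda_j-1)/4-j-d$. Moreover, $\tilde\lambda_1+\dots+\tilde\lambda_k$ is the largest integer that is at most $\lambda_1+\dots+\lambda_k$ and congruent to $k$ modulo $2$. Since $\tilde\lambda$ determines $\lambda$, strict dominance of Jordan types implies $\mu<\nu$.
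\end{proof}

\subsection{Words and catabolism}
A \emph{word} is a finite sequence of letters $\X_a,\Y_a$ with $a\in\mathbb Z$. It is \emph{dominant} if the subscripts of each color are nonnegative and weakly decreasing.

\begin{defn}
Choose an initial segment of the list of blocks of $\mu$ that contains all entries of nonzero size. Replace each single entry of size $a$ by $\X_a$ or $\Y_a$, according to its color. Replace each linked pair $A_i,B_j$, of sizes $a,b$, by
\[
\X_a\Y_b\qquad\text{or}\qquad \Y_{b+1}\X_{a-1}.
\]
The second choice is called a \emph{flip}. The dominant words obtained in this way are the \emph{standard words} of $\mu$. They form a set $\St(\mu)$, and $f(\bw)$ denotes the number of flips in $\bw$.
\end{defn}

Tableaux are semistandard and are identified with their row words, read from the last row to the first. We write $P(v)$ for the insertion tableau of a sequence $v$.

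\begin{defn}
Let $\bw$ be a dominant word with $\ell$ letters. Let $T=(T^X,T^Y)$ be a pair of tableaux with values in $\{1,\dots,\ell\}$. Suppose that each $j$ occurs in $T$ as often as the subscript of the $j$-th letter indicates. For $j=1,\dots,\ell$ perform the following step, stated when the $j$-th letter is $\X_a$. For $\Y_a$, exchange $X$ and $Y$.
\begin{quote}
If $T^Y$ contains $j$, stop. Otherwise the first row of $T^X$ has the form $j^av$. Delete this row and replace $T^Y$ by $P(v\,T^Y)$.
\end{quote}
We call $T$ \emph{catabolizable}, and write $T\in\Cat(\bw)$, if all $\ell$ steps can be performed. Its \emph{charge} $\ch(T)$ is the sum of the lengths of the sequences $v$.
\end{defn}

\section{Main theorem}\label{sec:main}
Let $\sh(T)$ be the bipartition formed by the shapes of $T^X$ and $T^Y$, and put
\[
\bG_\mu=\sum_{\bw\in\St(\mu)}\ \sum_{T\in\Cat(\bw)}t^{f(\bw)+\ch(T)}\,s_{\sh(T)}.
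\]
For $\nu\vdash n/2$, let $\chi_{\nu,\pm}$ be the constituents of the restriction of $s_{(\nu,\nu)}$ to $W_n'$. We label them so that $\delta_\nu=\chi_{\nu,+}-\chi_{\nu,-}$ takes the value $2^{\ell(\rho)}\chi^\nu(\rho)$ on elements of $S_n$ of cycle type $2\rho$. Let $K^A_{\nu\alpha}(t)$ be the Kostka--Foulkes polynomial.

\begin{thm}\label{thm:main}
Let $G$ be $Sp_N$, $SO_N$ or $Spin_N$ in any characteristic. Fix a series, with parameters $(r,s)$ as in \ref{ss:gsc}.
\begin{enumerate}
\item If $W=W_n$, then $\bK_\mu=\bG_\mu$ for all $\mu$. That is,
\[
K_{\nu,\mu}(t)=\sum_{\bw\in\St(\mu)}\ \sum_{\substack{T\in\Cat(\bw)\\ \sh(T)=\nu}}t^{f(\bw)+\ch(T)}.
\]
\item If $W=W_n'$, then $\bK_{\{\alpha,\beta\}}=\Res^{W_n}_{W_n'}\bG_{(\alpha,\beta)}$ for $\alpha\ne\beta$, and
\[
\bK_{\alpha,\pm}=\frac12\Res^{W_n}_{W_n'}\bG_{(\alpha,\alpha)}\pm\frac12\sum_\nu K^A_{\nu\alpha}(t^2)\,\delta_\nu .
\]
\end{enumerate}
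\end{thm}

Evaluating at the identity gives the Betti numbers. Let $f^\alpha$ be the number of standard tableaux of shape $\alpha$. For $T$ of shape $(\alpha,\beta)$ put $\dim T=\binom n{|\alpha|}f^\alpha f^\beta$.

\begin{cor}
If $(u,\epsilon)$ lies in the principal series and has label $\mu$, then
\[
\sum_i\dim\Hom_{A(u)}(\epsilon,H^{2i}(\cB_u))\,x^i=\sum_{\bw\in\St(\mu)}\sum_{T\in\Cat(\bw)}\dim T\cdot x^{\fa(\mu)-f(\bw)-\ch(T)}.
\]
The right side is to be halved when $W=W_n'$ and $\mu=(\alpha,\alpha)$.
\end{cor}

\begin{example}
Let $G=Sp_6$ in odd characteristic, so that $(r,s)=(2,1)$ in the principal series.

For $\lambda=(3,3)$ we have $\mu=((1),(2))$, and $A_1=B_1$ are linked. The standard words are $\X_1\Y_2$ and, with one flip, $\Y_3\X_0$. The first admits the pairs $(1,22)$, $(12,2)$, $(122,\emptyset)$, of charges $0,1,2$. The second admits only $(\emptyset,111)$, of charge $0$. Hence
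\[
\bK_\mu=s_{((1),(2))}+t\big(s_{((2),(1))}+s_{(\emptyset,(3))}\big)+t^2s_{((3),\emptyset)},
\]
and the Poincar\'e polynomial is $3x^2+4x+1$.

For $\lambda=(2,2,1,1)$ and $\epsilon(2)=-1$ we have $\mu=(\emptyset,(2,1))$. The only standard word is $\Y_2\X_0\X_0\Y_1$. It admits $(\emptyset,11/4)$, $(4,11)$, $(\emptyset,114)$, of charges $0,1,2$, where the slash separates rows. So the $\epsilon$-part of the cohomology has Poincar\'e polynomial $2x^4+3x^3+x^2$. Both results agree with the values listed in \cite[\S4]{Kim}.
\end{example}

In the next three sections, $r\ge2$ is any integer and $s$ is any real number.

\section{Creation operators}\label{sec:op}
Define operators $S^X_a$ and $\X_a$ on $R$ as the coefficients of $z^a$ in
\[
S^X(z)f=\Omega[zX]\,f[X-z^{-1},Y],\qquad \X(z)f=\Omega[zX]\,f[X-z^{-1},Y+tz^{-1}].
\]
Define $S^Y_a$ and $\Y_a$ by exchanging the colors. A word $\bw$ is now also an operator, and we put $H_\bw=\bw\cdot1$. Note that $\X_0\cdot1=1$ and $\X_{-1}\cdot1=0$.

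\begin{lem}\label{lem:rel}
We have $\X_a\X_b=-\X_{b-1}\X_{a+1}$, and likewise for $\Y$. In particular $\X_a\X_{a+1}=\Y_a\Y_{a+1}=0$. Moreover,
\begin{equation}\label{eq:D}
\D_{a,b}:=\X_a\Y_b+t\,\Y_{b+1}\X_{a-1}=\Y_b\X_a+t\,\X_{a+1}\Y_{b-1}.
\end{equation}
\end{lem}

\begin{proof}
By definition, $\X(z)\X(z')$ is $1-z'/z$ times an expression symmetric in $z,z'$. This gives the first relation. Both $(1-tz'/z)\X(z)\Y(z')$ and $(1-tz/z')\Y(z')\X(z)$ send $f$ to
\[
\Omega[zX+z'Y]\,f[X-1/z+t/z',\,Y-1/z'+t/z].
\]
Comparing coefficients of $z^az'^b$ gives \eqref{eq:D}.
\end{proof}

\begin{defn}
Take an initial segment of the blocks of $\mu$ containing all entries of nonzero size. Replace single entries by their letters, and replace each linked pair $A_i,B_j$ by $\D_{\alpha_i,\beta_j}$. Let $\bH_\mu$ be the product of these operators, in order, applied to $1$.
\end{defn}

Since $\X_0$, $\Y_0$ and $\D_{0,0}$ fix $1$, the choice of segment is immaterial.

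\begin{lem}\label{lem:words}
$\bH_\mu=\sum_{\bw\in\St(\mu)}t^{f(\bw)}H_\bw$.
\end{lem}

\begin{proof}
Expand each $\D$ by the first expression in \eqref{eq:D}. We must show that every non-dominant term vanishes. Such a term has a flipped pair $A_i,B_j$ for which one of the following holds.

Suppose first that $\alpha_{i+1}=\alpha_i=a$ and $A_{i+1}$ is not in a flipped pair. Then $B_{j+1}\le B_j-r<A_{i+1}+1$, so the next block contains $A_{i+1}$. If this block lies in the chosen segment, the word contains $\X_{a-1}\X_a=0$. Otherwise $a=0$ and the word ends in $\X_{-1}$.

Suppose instead that $\beta_{j-1}=\beta_j=b$ and $B_{j-1}$ is not in a flipped pair. If $A_{i-1}$ exists, then $A_{i-1}\ge A_i+r>B_{j-1}-1$. So the preceding block contains $B_{j-1}$, and the word contains $\Y_b\Y_{b+1}=0$.
\end{proof}

We also need expansions in terms of $S^X$ and $S^Y$. We use coefficients in $\mathbb Q[[t]]$, where the sums below converge.

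\begin{lem}\label{lem:exp}
The following identities hold, as do those obtained by exchanging colors:
\begin{align}
\X_a&=\sum_{k\ge0}t^kS^X_{a+k}\,h_k[Y]^\perp,\label{eq:up}\\
\theta\X_a\theta^{-1}&=\sum_{k\ge0}(-t)^kS^X_{a-k}\,e_k[Y],\label{eq:down}\\
\theta\D_{a,b}\theta^{-1}&=(1-t^2)\sum_{k,l\ge0}(-t)^{k+l}S^X_{a-k}S^Y_{b-l}\,e_k[Y]\,e_l[X].\label{eq:downD}
\end{align}
\end{lem}

\begin{proof}
The first is the definition. Substitution gives $\theta\X(z)\theta^{-1}=S^X(z)\Omega[-tzY]$, which is the second. Put
\[
M(z,z')=S^X(z)S^Y(z')\,\Omega[-tzY-tz'X]=\sum M_{a,b}z^az'^b.
\]
Since $\Omega[-tzY]S^Y(z')=(1-tz/z')S^Y(z')\Omega[-tzY]$, we get
\[
\theta\X_a\Y_b\theta^{-1}=M_{a,b}-tM_{a-1,b+1}.
\]
Symmetrically, $\theta\Y_{b+1}\X_{a-1}\theta^{-1}=M_{a-1,b+1}-tM_{a,b}$. Thus $\theta\D_{a,b}\theta^{-1}=(1-t^2)M_{a,b}$.
\end{proof}

\section{Orthogonality}\label{sec:orth}
For a finitely supported integer sequence $\alpha$, put $s_\alpha=\det(h_{\alpha_i-i+j})$. This is zero unless $(\alpha_i-i)$ is a rearrangement of $(\alpha'_i-i)$ for a partition $\alpha'$, and then it is $\pm s_{\alpha'}$. In a single alphabet we have the standard identities
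\begin{equation}\label{eq:pieri}
S_as_\alpha=s_{(a,\alpha)},\qquad h_k^\perp s_\alpha=\sum_\delta s_{\alpha-\delta},\qquad e_ks_\alpha=\sum_{\delta'}s_{\alpha+\delta'}.
\end{equation}
Here $\delta$ runs over sequences of nonnegative integers with sum $k$, and $\delta'$ over sequences of zeros and ones with sum $k$.

Color the positions $1,2,\dots$, using each color infinitely often. For a finitely supported integer sequence $\gamma'$, let $s_{\gamma'}\in R$ be the product of the determinants of its two color subsequences. Put $v_j=\gamma'_j-ri$ if $j$ is the $i$-th position of color $X$, and $v_j=\gamma_j'-ri-s$ if it is the $i$-th position of color $Y$. For a finite set $I$ of positions, let $\inv_=(I)$ count the pairs $i<j$ of the same color with $i\notin I$ and $j\in I$.

\begin{lem}\label{lem:str}
If $s_{\gamma'}=\pm s_\nu$ for a bipartition $\nu$, then
\[
\sigma_k(\nu)=\max_{|I|=k}\Big(\sum_{j\in I}v_j+(r-1)\inv_=(I)\Big).
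\]
\end{lem}

\begin{proof}
Let $\nu=(\alpha',\beta')$, and let $(g_i)$ be the $X$-subsequence of $\gamma'$. Then $\sum_{i\le m}(\alpha'_i-i)$ is the maximum of $\sum_{i\in J}(g_i-i)$ over sets $J$ with $|J|=m$. Hence
\[
\sum_{i\le m}(\alpha_i'-ri)=\max_{|J|=m}\Big(\sum_{i\in J}(g_i-ri)+(r-1)\Big(\sum_{i\in J}i-\binom{m+1}2\Big)\Big).
\]
The last bracket counts the pairs $i<j$ with $i\notin J$ and $j\in J$. Add the analogous formula for $k-m$ entries of color $Y$, and maximize over $m$.
\end{proof}

\begin{lem}\label{lem:upper}
$\bH_\mu\in s_\mu+\sum_{\nu>\mu}\mathbb Z[t]s_\nu$.
\end{lem}

\begin{proof}
For a linked pair in positions $j,j+1$, use the expression in \eqref{eq:D} whose first term begins with the color $c_j$. The first term has values $(\xi_j,\xi_{j+1})$. The second has the colors exchanged and values $(\xi_{j+1}+1,\xi_j-1)$, and $\xi_{j+1}+1>\xi_j$.

Now expand each word by \eqref{eq:up} and \eqref{eq:pieri}. Every term with $k>0$ moves units from later positions to earlier ones. So, apart from $s_\mu$, every term has $v_1+\dots+v_k\ge\sigma_k(\mu)$ for all $k$, with strict inequality for some $k$. Apply Lemma \ref{lem:str} with $I=\{1,\dots,k\}$.
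\end{proof}

For the opposite estimate, use the colors $c_j$ of $\mu$. Let $\inv_{\ne}(I)$ count the pairs $i,j$ of different colors with $\xi_i-\xi_j\ge1$, $i\notin I$ and $j\in I$. Put
\[
\phi(I)=\sum_{j\in I}\xi_j+(r-1)\inv_=(I)+\inv_{\ne}(I).
\]

\begin{lem}\label{lem:exch}
If $|I|=k$, then $\phi(I)\le\sigma_k(\mu)$.
\end{lem}

\begin{proof}
Call a set \emph{packed} if it is an initial segment within each color. Let $I_0$ be the packed set with as many positions of each color as $I$. We first show that $\phi(I)\le\phi(I_0)$.

Linked pairs are ordered in the same way by their $X$-members and by their $Y$-members. So among the linked pairs that meet $I_0$ in exactly one position, that position always has the same color. By symmetry, assume that it is $X$. For positions $x,y$ of colors $X,Y$, write $x\prec y$ if $\xi_x>\xi_y-1$, and $y\prec x$ otherwise. Define $\phi'$ like $\phi$, but let the last term count the pairs $i\prec j$ with $i\notin I$ and $j\in I$. The additional pairs are the linked pairs with $x\notin I$ and $y\in I$. Hence $\phi(I)\le\phi'(I)$ and $\phi(I_0)=\phi'(I_0)$.

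Suppose that $j\in I$ and that the preceding position $i$ of the same color is not in $I$. Replace $j$ by $i$, and let $g=\xi_i-\xi_j$, an integer $\ge r$. The first term of $\phi'$ increases by $g$, and the second decreases by $r-1$. The third decreases by the number of $l$ with $i\prec l\prec j$. These $\xi_l$ have one color and lie in a half-open interval of length $g$. So there are at most $\lceil g/r\rceil\le g-r+1$ of them. Thus $\phi'$ does not decrease, and repeating the move gives $\phi'(I)\le\phi'(I_0)$.

Now let $I$ be packed and different from $\{1,\dots,k\}$. Let $i$ be the first position outside $I$, and let $j$ be the last position in $I$. Then $i<j$ and $c_i\ne c_j$. Replacing $j$ by $i$ gives a packed set and increases the first term of $\phi$ by $g=\xi_i-\xi_j\ge0$. The pairs lost from $\inv_{\ne}$ are of two kinds:
\[
(i,l)\ \text{ with }\ \xi_j\le\xi_l\le\xi_i-1,\qquad (l,j)\ \text{ with }\ \xi_j+1\le\xi_l\le\xi_i.
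\]
If $g<1$, there are none. If $g\ge1$, then $(i,j)$ is of both kinds, so there are at most $2\lfloor(g-1)/r\rfloor+1\le g$. Hence $\phi$ does not decrease. Repeating the move, we reach $\phi(\{1,\dots,k\})=\sigma_k(\mu)$.
\end{proof}

\begin{prop}\label{prop:orth}
If $\mu\not\sim\nu$, then $\langle\bH_\mu,\bH_\nu\rangle_t=0$.
\end{prop}

\begin{proof}
Expand $\theta\bH_\mu$ block by block, using \eqref{eq:down}, \eqref{eq:downD} and \eqref{eq:pieri}. Each position gives at most one unit to each position of the other color in a later block. So $\theta\bH_\mu$ is a convergent combination of functions $s_{\gamma'}$ of the following form. There is a finite set of pairs $(i,j)$ with $c_i\ne c_j$ and $\xi_i-\xi_j\ge1$, and $\gamma'$ arises from $\gamma$ by moving one unit from $i$ to $j$ for each of them.

For such $\gamma'$ we have $\sum_{j\in I}v_j\le\sum_{j\in I}\xi_j+\inv_{\ne}(I)$. By Lemmas \ref{lem:str} and \ref{lem:exch}, $\theta\bH_\mu$ involves only $s_\rho$ with $\rho\le\mu$. By Lemma \ref{lem:upper}, $\langle\bH_\nu,\theta\bH_\mu\rangle_0\ne0$ then forces $\nu\le\mu$. The form is symmetric, so it also forces $\mu\le\nu$.
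\end{proof}

\section{Catabolism and Demazure crystals}\label{sec:cat}
\begin{prop}\label{prop:cat}
For every dominant word $\bw$,
\[
H_\bw=\sum_{T\in\Cat(\bw)}t^{\ch(T)}s_{\sh(T)}.
\]
\end{prop}

\subsection{Results on crystals}
We use crystals of type $A^{(1)}_{M-1}$, where $M$ is large. Nodes are indexed by $k\in\mathbb Z/M$, the fundamental weights are $\Lambda_k$, and the operators are $\tilde e_k,\tilde f_k$. Tensor products follow Kashiwara's convention: $\tilde e_k$ acts on the first factor of $b_1\otimes b_2$ if and only if $\varphi_k(b_1)\ge\varepsilon_k(b_2)$. Let $u_\Lambda$ be the highest element of the highest weight crystal $B(\Lambda)$.

For a subset $S$ of a crystal, let $\cF_kS$ be its closure under $\tilde f_k$. A Demazure crystal is a set $\cF_{k_1}\cdots\cF_{k_m}\{u_\Lambda\}$. Call $S$ a \emph{Demazure set} if every connected component meeting $S$ is isomorphic to some $B(\Lambda)$ and meets $S$ in a Demazure crystal. Then $\cF_kS$ is also a Demazure set.

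Let $B^a$ be the crystal of vectors $(x_k)_{k\in\mathbb Z/M}$ of nonnegative integers with sum $a$. The operator $\tilde e_k$ moves one unit from place $k+1$ to place $k$. Let $b^a_k$ be the vector concentrated at $k$. We use three known results.
\begin{enumerate}
\item[(C1)] A Demazure set is closed under every $\tilde e_k$. It meets each $k$-string in nothing, in its top element only, or in the whole string \cite{Ka}.
\item[(C2)] If $S$ is a Demazure set and $\Lambda$ is dominant, then $u_\Lambda\otimes S$ is a Demazure set \cite{LLM,Jo}; see also \cite[\S2.2]{BMP}.
\item[(C3)] There is an isomorphism $B(a\Lambda_{k+1})\cong B(a\Lambda_k)\otimes B^a$ sending $u_{a\Lambda_{k+1}}$ to $u_{a\Lambda_k}\otimes b^a_{k+1}$ \cite{KMN1,KMN2}.
\end{enumerate}
Tensor (C3) on the left with $B(\Lambda)$. It follows that $B(\Lambda+a\Lambda_{k+1})$ is isomorphic to the component of $u_{\Lambda+a\Lambda_k}\otimes b^a_{k+1}$ in $B(\Lambda+a\Lambda_k)\otimes B^a$.

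\subsection{Cyclic tabloids}
Let $\bw$ have subscripts $a_1,\dots,a_\ell$. Regard $b\in B^{a_1}\otimes\dots\otimes B^{a_\ell}$ as a family of weakly increasing rows $R_k$, $k\in\mathbb Z/M$. The multiplicity of $j$ in $R_k$ is the $k$-th coordinate of the $j$-th factor. Put $z^b=\prod_kz_k^{|R_k|}$.

Choose two nodes $p,q$. They cut the cycle into the arcs $p+1,\dots,q$ and $q+1,\dots,p$, and we assume that each arc has more than $2\ell$ elements. Let $J$ be the set of the other nodes. Put
\begin{align*}
X&=z_{p+1}+\dots+z_q,& T^X(b)&=P(R_q\cdots R_{p+1}),\\
Y&=z_{q+1}+\dots+z_p,& T^Y(b)&=P(R_p\cdots R_{q+1}).
\end{align*}
By the crystal form of the RSK correspondence, the $J$-components are exactly the fibers of $b\mapsto T(b)=(T^X(b),T^Y(b))$. The fiber over $T$ has character $s_{\sh(T)}$. Its highest element has the rows of $T^X$ in places $p+1,p+2,\dots$ and those of $T^Y$ in places $q+1,q+2,\dots$.

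Let $\cC=\cC(\bw;p,q)$ be the set of $b$ with $T(b)\in\Cat(\bw)$, and write $\ch(b)=\ch(T(b))$. Call a function on a Demazure set a \emph{$(p,q)$-grading} if $\tilde e_p$ and $\tilde e_q$ lower it by $1$ and the other $\tilde e_k$ preserve it, whenever the result is nonzero. The arcs may be arbitrarily long, so Proposition \ref{prop:cat} follows from part (2) of the next lemma.

\begin{lem}
Let $\bw$ be dominant. Let $g\ge0$ be an integer bounding the subscripts of its letters $\X$, and $h\ge0$ one bounding those of its letters $\Y$.
\begin{enumerate}
\item The set $u_{g\Lambda_p+h\Lambda_q}\otimes\cC$ is a Demazure set, and $\ch$ is a $(p,q)$-grading on it.
\item $\sum_{b\in\cC}t^{\ch(b)}z^b=H_\bw[X,Y]$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $\ell$, the case $\ell=0$ being trivial. By symmetry let $\bw=\X_a\bw'$. It suffices to prove (1) for $g=a$. Indeed, increasing $g$ preserves the Demazure property by (C2), and it only removes arrows. Put $\Lambda=a\Lambda_p+h\Lambda_q$.

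Let $\cC'=\cC(\bw';p+1,q)$, with values $2,\dots,\ell$, and let $\cS=b^a_{p+1}\otimes\cC'$. Since $\bw$ is dominant, the induction hypothesis applies to $u_{a\Lambda_{p+1}+h\Lambda_q}\otimes\cC'$. By the consequence of (C3), this set is identified with $u_\Lambda\otimes\cS$, which is therefore a Demazure set. Define
\[
E(u_\Lambda\otimes b^a_{p+1}\otimes b')=\ch(b')+|R_{p+1}(b')|.
\]
The first summand is a $(p+1,q)$-grading. The second is raised by $\tilde e_{p+1}$, lowered by $\tilde e_p$, and preserved by the other $\tilde e_k$. So $E$ is a $(p,q)$-grading.

Consider a component meeting $u_\Lambda\otimes\cS$. By (C1), on the intersection $E$ equals a constant plus the number of operators $\tilde f_p,\tilde f_q$ needed to reach the element from the highest one. This number is determined by the affine weight. So the same formula extends $E$ to a $(p,q)$-grading of the whole component.

For $k\in J$, the crystal operators ignore the factor $u_\Lambda$. Apply operators $\cF_k$ with $k\in J$ to $\cS$ until the set stabilizes, and call the result $\cS^+$. Then $u_\Lambda\otimes\cS^+$ is a Demazure set. By (C1), $\cS^+$ is the union of the $J$-components whose highest element lies in $\cS$.

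Let $b$ be a $J$-highest element, with $T(b)=T$. All its $1$'s lie in $R_{p+1}$ exactly when $T^Y$ contains no $1$. In that case write $R_{p+1}=1^av$, and let $b'$ be obtained by deleting the $1$'s. For the nodes $p+1,q$, the tableaux of $b'$ are $T^X$ without its first row, and $P(v\,T^Y)$. This is the first step of catabolism. Hence $b\in\cS$ if and only if $T\in\Cat(\bw)$, and in that case $E(u_\Lambda\otimes b)=\ch(T)$. Both $E$ and $\ch$ are constant on $J$-components. So $\cS^+=\cC$ and $E=\ch$ on $\cC$, which proves (1).

For (2), let $\pi$ be the Weyl symmetrization operator of the two arcs, which sends a dominant monomial to the product of the two Schur polynomials. It is linear over polynomials symmetric in $X$ and in $Y$, and $\pi(z_{p+1}^m)=h_m[X]$ for $m\ge0$. For $k\in J$, it takes the same value on the character of a $k$-string as on the top monomial of that string. By (C1), $\pi(\sum_{b\in S}t^Ez^b)$ is therefore unchanged at each passage from $S$ to $\cF_kS$ above. The character of $\cC$ is symmetric, so the induction hypothesis gives
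\[
\sum_{b\in\cC}t^{\ch(b)}z^b=\pi\Big(\sum_{b\in\cS}t^{E}z^b\Big)=\pi\Big(z_{p+1}^a\,H_{\bw'}[X-z_{p+1},\,Y+tz_{p+1}]\Big).
\]
Write $H_{\bw'}[X-z,Y+tz]=\sum_mz^mF_m[X,Y]$. The right side is then $\sum_mh_{a+m}[X]F_m$, which is $\X_aH_{\bw'}$ by definition.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
Lemma \ref{lem:words} and Proposition \ref{prop:cat} give $\bG_\mu=\bH_\mu$. To compare this with $\bK_\mu$, we use the usual uniqueness argument.

\begin{lem}\label{lem:uniq}
Let $\fa$ be a real function on the irreducible characters of $W$. There is at most one family $(F_\chi)$ with the following two properties:
\begin{enumerate}
\item $F_\chi-\chi$ is a combination of characters $\chi'$ with $\fa(\chi')<\fa(\chi)$;
\item $\langle F_\chi,F_{\chi'}\rangle_t=0$ whenever $\fa(\chi)\ne\fa(\chi')$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be the span of the $\chi'$ with $\fa(\chi')<\fa(\chi)$. It is also spanned by the corresponding $F_{\chi'}$. So the difference of two choices of $F_\chi$ lies in $V$ and is orthogonal to $V$. The form is nondegenerate on $V$, since its Gram matrix is the identity at $t=0$.
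\end{proof}

By Theorem \ref{thm:LS} and Lemma \ref{lem:a}, the family $(\bK_\chi)$ has these properties. If $W=W_n$, then so does $(\bH_\mu)$, by Lemma \ref{lem:upper} and Proposition \ref{prop:orth}. This proves Theorem \ref{thm:main}(1).

Now let $W=W_n'$, so that $s=0$. By \eqref{eq:D} we have $\tau\bH_{(\alpha,\beta)}=\bH_{(\beta,\alpha)}$, and clearly $(\alpha,\beta)\sim(\beta,\alpha)$. Since
\[
\langle\Res f,\Res g\rangle_t=\langle f,g+\tau g\rangle_t,
\]
the restrictions of $\bH_\mu$ and $\bH_\nu$ are orthogonal when $\mu\not\sim\nu$.

Conjugation by an element of $W_n\setminus W_n'$ fixes all restrictions and negates each $\delta_\nu$. So the $\delta_\nu$ are orthogonal to all restrictions. They are supported on elements whose cycles are all positive and of even length \cite[\S10.4]{GP}, and their values give
\[
\langle\delta_\nu,\delta_{\nu'}\rangle_t=2\sum_{\rho\vdash n/2}z_\rho^{-1}\chi^\nu(\rho)\chi^{\nu'}(\rho)\prod_i(1-t^{2\rho_i}).
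\]
By the orthogonality of Hall--Littlewood functions \cite[III.4, III.6]{Mac}, the sums $\sum_\nu K^A_{\nu\alpha}(t^2)\delta_\nu$ are pairwise orthogonal. Each is $\delta_\alpha$ plus terms in which $\nu$ strictly dominates $\alpha$, and for these $(\nu,\nu)>(\alpha,\alpha)$. So the right sides in Theorem \ref{thm:main}(2) have both properties of Lemma \ref{lem:uniq}. This completes the proof. \qed

\begin{rmk}
The equality $\bG_\mu=\bH_\mu$ and the characterization by Lemma \ref{lem:uniq} hold for all $(r,s)$. For $r=2n+2$ and $s=n+1$ there are no linked entries, and the only standard word is $\X_{\alpha_1}\Y_{\beta_1}\X_{\alpha_2}\Y_{\beta_2}\cdots$. This gives a tableau formula for all the double Kostka polynomials considered in \cite{LiS}.
\end{rmk}

\section{Restriction formulas}\label{sec:res}
Suppose that the product defining $\bH_\mu$ uses $\ell$ entries. For $\delta\in\mathbb Z_{\ge0}^\ell$, let $\bH^\delta_\mu$ be the same product with each size $\gamma_j$ replaced by $\gamma_j-\delta_j$.

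\begin{thm}\label{thm:res}
For a series with $W=W_n$ and for $1\le k\le n$,
\[
\Res^{W_n}_{W_{n-k}\times W_k}\bK_\mu=\sum_{|\delta|=k}\bH_\mu^\delta\boxtimes\prod_jh_{\delta_j}[c_j].
\]
On the parabolic subgroup $W_{n-k}\times S_k$, the second factor is the permutation character $h_\delta$. If $w'\in W_{n-k}$, and $w''\in W_k$ is a $k$-cycle of sign $\eta$, then
\[
\bK_\mu(w'w'')=\sum_{c_j=X}\bH_\mu^{k\mathbf e_j}(w')+\eta\sum_{c_j=Y}\bH_\mu^{k\mathbf e_j}(w'),
\]
where $\mathbf e_j$ is the $j$-th unit vector.
\end{thm}

\begin{proof}
Restriction is the substitution $(X,Y)\mapsto(X+X',Y+Y')$. It turns $\X(z)$ into $\Omega[zX']\X(z)$ and $\Y(z)$ into $\Omega[zY']\Y(z)$. Hence it turns $\D_{a,b}$ into $\sum_{i,j} h_i[X']h_j[Y']\D_{a-i,b-j}$. This gives the first formula. If $\delta$ has two or more nonzero parts, the second factor is induced from a subgroup containing no $k$-cycle. This gives the last formula.
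\end{proof}

Type $D$ follows by further restriction, using Theorem \ref{thm:main}(2). The $\bH^\delta_\mu$ need not themselves be graded Springer characters. We finish by rewriting them as combinations of such characters when $k=1$ and $G$ is $Sp_N$ or $SO_N$ in odd characteristic.

Write $B_i^\epsilon$ for the letter attached in \ref{ss:gsc} to a good part $i$ with sign $\epsilon$. Its color and subscript depend on its place in the word. Write $D_i$ for the operator attached to a pair $(i,i)$ of the other parity. Lemma \ref{lem:rel} becomes
\begin{gather*}
B_i^\epsilon B_j^{-\epsilon}=-B_j^\epsilon B_i^{-\epsilon},\qquad
B_i^\epsilon B_j^\epsilon+tB_j^{-\epsilon}B_i^{-\epsilon}=B_{j-2}^{-\epsilon}B_{i+2}^{-\epsilon}+tB_{i+2}^\epsilon B_{j-2}^\epsilon,\\
D_i=B_{i-1}^\epsilon B_{i+1}^\epsilon+tB_{i+1}^{-\epsilon}B_{i-1}^{-\epsilon}.
\end{gather*}
Restriction to $W_{n-1}$ acts on these products as the derivation $\partial$ with $\partial B_i^\epsilon=B_{i-2}^\epsilon$.

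Put $B=B_i^\epsilon$, $C=B^\epsilon_{i-2}$ and $D=D_{i-1}$, and let a bar reverse the sign. The relations give
\[
B\bar B=0,\quad \bar CB=-\bar BC,\quad CB=D-t\bar B\bar C,\quad DB=tBD,\quad CD=tDC.
\]
Hence $BCB^k=t^{k-1}B^kD$ for $k\ge1$, and $CB^k=t^{k-1}B^{k-1}D+t\bar B^2CB^{k-2}$ for $k\ge2$. Write $[m]=(1-t^m)/(1-t)$. We obtain $\partial B=C$ and $\partial B^2=D+BC-t\bar B\bar C$, and for $m\ge3$
\[
\partial B^m=[m-1]B^{m-2}D+B^{m-1}C+
\begin{cases}
t^{(m-1)/2}\bar B^{m-1}C&m\text{ odd},\\
t^{m/2-1}\bar B^{m-2}D-t^{m/2}\bar B^{m-1}\bar C&m\text{ even}.
\end{cases}
\]
Similarly $\partial D_i=(1+t)\sum_\epsilon(B^\epsilon_{i-1})^2$, so that
\[
\partial D_i^{\,m/2}=[m]\,D_i^{\,m/2-1}\sum_\epsilon(B_{i-1}^\epsilon)^2.
\]

Now let $m_i$ be the multiplicity of $i$ in $\lambda$, and let $m_{\ge i}=\sum_{j\ge i}m_j$. Moving $C$ past $D^{m_{i-1}/2}$ contributes $t^{m_{i-1}/2}$, and then every term is zero or a multiple of some $\bH_\nu$. The value of $\fa$ drops by
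\begin{itemize}
\item $m_{\ge i}-1$ when $(i,i)$ becomes $(i-1,i-1)$ and $i$ is not good;
\item $m_{\ge i}-2$ when $(i,i)$ becomes $(i-1,i-1)$ and $i$ is good;
\item $m_{\ge i}-1+m_{i-1}/2$ when $i$ becomes $i-2$.
\end{itemize}
Put $t=1/x$, multiply by $x^{\dim\cB_u}\epsilon(z)$, and sum over $\epsilon$. The result is \cite[Theorem 4.1]{Kim}, which is thus the case $k=1$ of Theorem \ref{thm:res} in the principal series.

\end{document}
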